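\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\OP}{O_{\PP}}
\newcommand{\oP}{o_{\PP}}
\newcommand{\one}{\mathbf 1}

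\title{Singularly interacting Brownian particles and the KPZ equation:\\ general initial data and the optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider ordered Brownian particles on the line whose collision local times are shared in the ratio $q/p=\exp\{\sigma\eps^{1/4}\}$. Banerjee, Budhiraja and Rudzis showed that, in equilibrium, the height function converges to the KPZ equation as $\eps\to0$. We remove the equilibrium assumption and determine the rate of convergence.

Convergence holds whenever the initial Hopf--Cole profiles converge as measures and their Gaussian integrals are tight. This includes flat and narrow wedge data, and reaches every initial measure whose heat flow is finite for all time. For every nonzero limit measure, we couple the particles with a white noise so that the rescaled height function stays within $O(\eps^{1/4}\log(1/\eps))$ of the KPZ solution with the same initial profile, locally uniformly at positive times. No coupling achieves a smaller order. For stationary and flat data the bound holds down to time zero. The proof matches Haar expansions of the microscopic and limiting noises, in the spirit of Koml\'os, Major and Tusn\'ady.
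\end{abstract}

\section{Introduction}

The Kardar--Parisi--Zhang (KPZ) equation $\partial_th=\frac12\Delta h+\frac12(\partial_xh)^2+\sigma\dot W$ is expected to describe weakly asymmetric one-dimensional systems, whatever their microscopic rule and initial profile. Here $\dot W$ is space-time white noise, and $h=\log u$, where $u$ solves the stochastic heat equation (SHE)
\begin{equation}\label{eq:she}
\partial_tu=\tfrac12\Delta u+\sigma u\dot W .
\end{equation}
Many limit theorems support this prediction. Much less is known about how closely a particle system can follow the equation.

This paper concerns ordered particles $\cdots\le X_i\le X_{i+1}\le\cdots$ solving
\begin{equation}\label{eq:sde}
X_i(t)=x_i+B_i(t)+pL_{i-1}(t)-qL_i(t),\qquad i\in\ZZ .
\end{equation}
The $B_i$ are independent Brownian motions. Each $L_i$ is continuous and nondecreasing, starts at zero, and increases only when $X_i=X_{i+1}$. Fix $\sigma>0$ and put
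\[
a=\sigma\eps^{1/4},\qquad A=\sigma\eps^{-1/4},\qquad p+q=1,\qquad q/p=e^a .
\]
Equation \eqref{eq:sde} is invariant under diffusive scaling, so we use rescaled coordinates throughout. Typical gaps then have size $\eps^{1/2}$. With $N_\eps(t,x)=\sup\{i:X_i(t)\le x\}$ and $\sup\emptyset=-\infty$, the microscopic Hopf--Cole transform is
\begin{equation}\label{eq:G}
\cG^\eps(t,x)=\kappa_\eps\exp\big\{aN_\eps(t,x-At)-Ax+\tfrac12A^2t\big\},
\end{equation}
where $\kappa_\eps>0$ is an arbitrary normalizing constant.

Banerjee, Budhiraja and Rudzis \cite[Theorem 2.5]{BBR} proved that $\cG^\eps$ converges to the SHE when the initial gaps are independent exponentials. They left other initial data open, and noted that their treatment of the unmollified field relies on equilibrium \cite[Remark 2.6]{BBR}. Theorem~\ref{thm:conv} proves convergence for general measure-valued limits, with no moment or H\"older assumptions.

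Our main result, Theorem~\ref{thm:rate}, gives in the same generality a coupling with a solution $u^\eps$ of \eqref{eq:she} such that, on compact sets,
\[
\sup|\log\cG^\eps-\log u^\eps|\quad\text{is of order}\quad\eps^{1/4}\log(1/\eps).
\]
It also shows that this order is optimal. Thus the particle count, whose fluctuations have size $\eps^{-1/4}$, follows the KPZ equation to within $O(\log(1/\eps))$ particles.

\subsection{Background and comparison with related work}

Finite systems with asymmetric collisions were studied in \cite{KPS}, and comparison principles for them in \cite{Sar}. Sasamoto and Spohn \cite{SS} found a self-duality and used it to analyze half-Poisson data at fixed $p$. The totally asymmetric system is treated in \cite{WFS,NQR}, and weakly asymmetric smooth interactions in equilibrium in \cite{DGP}.

The closest work is \cite{BBR}. We use two identities from Section 7.1 of that paper. One is the cancellation of local times in exponentially weighted sums, which is also the one-particle case of the duality in \cite{SS}. The other is a summation by parts formula, which appears here as \eqref{eq:nu}. We do not use its estimates or its martingale problem argument.

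For exclusion processes the Hopf--Cole method is due to Bertini and Giacomin \cite{BG}, under moment and H\"older bounds on the initial data. Narrow wedge data were added in \cite{ACQ}; see also \cite{DT}. These theorems give no rate. Gerencs\'er, Hsu and Steele \cite{GHS} recently obtained a sharp strong rate for a different problem, the approximation of the KPZ equation by mollifying its noise. We know of no earlier optimal rate for a particle system.

Dyadic couplings with logarithmic error go back to Koml\'os, Major and Tusn\'ady \cite{KMT}. The idea of proving optimality through exceptional increments goes back to B\'artfai \cite{Bar}. Martingale measures with different intensities were coupled by optimal transport in \cite{FGM}; we use a multiscale coupling instead.

\subsection{Proof of the optimal rate: key steps}

The Hopf--Cole field $G$ solves a heat equation driven by a martingale measure. Its intensity is exactly $\beta^2(G^2+(2A)^{-1}\partial_xG^2)$, with $\beta\to\sigma$ (Section~\ref{sec:prelim}). The SHE calls for the intensity $\beta^2G^2$. In Section~\ref{sec:coupling} we expand the two noises in Haar bases adapted to these intensities and identify the coefficients. The cost is a sum of squared Hellinger distances, and each of the $O(\log A)$ relevant scales contributes $O(A^{-2}\log A)$. This gives the rate in $L^2$, and with it the convergence theorem.

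A uniform estimate needs more, because a union bound costs a further logarithm. In Section~\ref{sec:small} we show that, around every point, the squared normalized oscillations of $G$ summed over \emph{all} scales are $O(\log A)$. This is the same order as the worst single scale, and it recovers the lost logarithm. Section~\ref{sec:final} completes the upper bound and proves the lower bound. The latter holds because $N_\eps(t,\cdot)$ is monotone, so it cannot follow the steepest descents of a locally Brownian profile.

\subsection{Notation}

We take $\eps$ small and set
\[
\ell=A^{-2}\log A,\qquad\delta=\ell^2,\qquad\eta=A^{-1}\log A=A\ell=\sqrt{\ell\log A}.
\]
Thus $\eta\asymp\eps^{1/4}\log(1/\eps)$. We write $Z_\eps=\OP(b_\eps)$ if $Z_\eps/b_\eps$ is tight as $\eps\to0$, and $\|\cdot\|_r$ for the norm of $L^r(\PP)$. Let $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$, $\omega_c(x)=e^{-cx^2}$, and $\|F\|_{c,T}^2=\int_0^T\!\int F^2\omega_c\,dx\,dt$. Positive constants $C,c,c'$ do not depend on $\eps$ and may change between occurrences. For $z=(t,x)$ put
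\[
P_z(s,y)=\one_{s<t}\,p_{t-s}(x-y),\qquad P^\delta_z(s,y)=\one_{s<t}\,p_{t-s+\delta}(x-y),\qquad \cI(F)(z)=\int P_zF\,dW .
\]
For a stochastic integral $Z$, we denote by $\langle Z\rangle$ the total quadratic variation of the martingale with the same integrand. Measures are evaluated on intervals of the form $(y,y']$.

\section{Model and Main Results}

A \emph{configuration} is a nondecreasing sequence $(x_i)_{i\in\ZZ}$ in $[-\infty,\infty]$ with $x_i/\sqrt i\to+\infty$ as $i\to+\infty$. Particles at $\pm\infty$ stay there and do not interact, so finite and one-sided systems are included. The configuration may depend on $\eps$. It is $\cF_0$-measurable, and the $B_i$ are $(\cF_t)$-Brownian motions. Let $(X^n,L^n)$ be the finite system obtained by keeping only the labels $|i|\le n$.

\begin{proposition}\label{prop:exist}
Almost surely, each coordinate of $(X^n,L^n)$ converges locally uniformly, and the limit solves \eqref{eq:sde}. If $x_i\le x_i'$ for all $i$, the corresponding limits satisfy $X_i\le X_i'$.
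\end{proposition}

We always use this solution. For exponential gaps it is the solution of \cite{BBR}, which is constructed there as the same limit.

Let $\cM$ be the set of nonnegative measures $\mu$ on $\RR$ with $\int\omega_c\,d\mu<\infty$ for all $c>0$. Equivalently, $p_t*\mu$ is finite for all $t>0$. We use the following facts \cite{CD,CK,CH}. For $\mu\in\cM$, the equation $u=p_t*\mu+\sigma\cI(u)$ has a unique solution. It is continuous on $(0,\infty)\times\RR$, strictly positive there if $\mu\neq0$, and satisfies
\begin{equation}\label{eq:umom}
\|u(t,x)\|_r\le C_{r,T}\,p_t*\mu(x),\qquad 0<t\le T,\quad r\ge2 .
\end{equation}
A random initial measure is always independent of $W$.

\begin{assumption}\label{as}
For every $c>0$ we have $\int\omega_c(y)\cG^\eps(0,y)\,dy=\OP(1)$. The measures $\cG^\eps(0,y)\,dy$ converge in distribution, in the vague topology, to a measure $\mu$.
\end{assumption}

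The limit then belongs to $\cM$ almost surely. As in \cite{BBR}, random fields converge \emph{locally uniformly in distribution} if they differ by $\oP(1)$, uniformly on compact sets, from continuous fields that converge in distribution.

\begin{theorem}[Convergence]\label{thm:conv}
Suppose Assumption~\ref{as} holds, and let $u$ solve \eqref{eq:she} from $\mu$.
\begin{enumerate}
\item $\cG^\eps\to u$ locally uniformly in distribution on $(0,\infty)\times\RR$.
\item If $\cG^\eps(0,\cdot)$ converges locally uniformly in distribution to a continuous $u_0$, the convergence holds on $[0,\infty)\times\RR$.
\end{enumerate}
The same conclusions hold for $p_{\delta_\eps}*\cG^\eps(t,\cdot)$ whenever $\delta_\eps\to0$.
\end{theorem}

For the rate, let $f^\eps$ be $\cF_0$-measurable densities of measures in $\cM$ such that
\begin{equation}\label{eq:f}
\int\omega_c(y)\,|\cG^\eps(0,y)-f^\eps(y)|\,dy=\OP(\eta)\qquad\text{for all }c>0 .
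\end{equation}
The choice $f^\eps=\cG^\eps(0,\cdot)$ is always available.

\begin{theorem}[Optimal rate]\label{thm:rate}
Suppose Assumption~\ref{as} and \eqref{eq:f} hold, with $\mu\ne0$ almost surely.
\begin{enumerate}
\item On an extension of the probability space there is a white noise, independent of $\cF_0$, such that the solution $u^\eps$ of \eqref{eq:she} from $f^\eps$ satisfies, for every compact $Q\subset(0,\infty)\times\RR$,
\begin{equation}\label{eq:rate}
\sup_Q|\log\cG^\eps-\log u^\eps|=\OP\big(\eps^{1/4}\log(1/\eps)\big).
\end{equation}
\item Suppose also that the hypothesis of Theorem~\ref{thm:conv}(ii) holds with $u_0>0$, and that for every $R$
\[
\sup_{|y|\le R}|\cG^\eps(0,y)-f^\eps(y)|=\OP(\eta),\qquad
\sup_{-R\le y<y'\le R}\frac{|f^\eps(y')-f^\eps(y)|}{\sqrt{(y'-y)\log(2+1/(y'-y))}}=\OP(1).
\]
Then \eqref{eq:rate} holds for every compact $Q\subset[0,\infty)\times\RR$.
\item Under any couplings of $\cG^\eps$ and $u^\eps$, for every $t>0$, every interval $J$ of positive length and every $c<\sigma/8$,
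\[
\PP\Big(\sup_{x\in J}|\log\cG^\eps(t,x)-\log u^\eps(t,x)|\ge c\,\eps^{1/4}\log(1/\eps)\Big)\longrightarrow1 .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item \textup{(Stationary and flat data.)} Let $\kappa_\eps=1$ and $x_0=0$. Let the gaps be either independent exponentials of mean $\eps^{1/2}$, or all equal to $\eps^{1/2}$. Then \eqref{eq:rate} holds on compact subsets of $[0,\infty)\times\RR$, and its order is optimal. Here $u^\eps$ has the law of the SHE started from $e^{\sigma B}$, with $B$ a two-sided Brownian motion, or from $1$, respectively.
\item \textup{(Narrow wedge.)} Let $\kappa_\eps=A$, $x_i=0$ for $i\le0$, and $x_i=\infty$ for $i>0$. Then $\cG^\eps$ converges on $(0,\infty)\times\RR$ to the SHE started from the unit mass at $0$.
\end{enumerate}
\end{corollary}

\begin{remark}
Every $\mu\in\cM$ occurs in Theorem~\ref{thm:conv}. Take $\kappa_\eps=1$ and
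\[
N_\eps(0,y)=\Big\lfloor a^{-1}\log\int_{[-A,A]}Ae^{Av}\one_{v\le y}\,\mu(dv)\Big\rfloor .
\]
Then $\cG^\eps(0,\cdot)$ is within a factor $e^a$ of the convolution of $\mu|_{[-A,A]}$ with $Ae^{-Ay}\one_{y\ge0}$.
\end{remark}

\begin{remark}
Assumption~\ref{as} allows the initial data to converge arbitrarily slowly, so some matching condition such as \eqref{eq:f} is needed for a rate. For the narrow wedge, \eqref{eq:rate} refers to the SHE started from $Ae^{-Ay}\one_{y\ge0}$. We do not claim this rate relative to the point mass itself. We also do not determine the best constant in \eqref{eq:rate}.
\end{remark}

\section{Construction of the particle system}

We use two comparison results for finite systems with continuous driving paths in place of $x_i+B_i$ \cite[Theorems 3.1 and 3.2]{Sar}. First, raising the initial values and increments of the driving paths raises all positions. Second, raising the initial values and increments of their successive differences lowers all increments of the local times.

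Suppose $\partial_s\psi+\frac12\partial_y^2\psi=0$. We have $pe^{a(i+1)}=qe^{ai}$, and $X^n_i=X^n_{i+1}$ on the support of $dL^n_i$. It\^o's formula therefore gives the local time cancellation
\begin{equation}\label{eq:cancel}
d\sum_{i=k}^ne^{ai}\psi(s,X^n_i)=\sum_{i=k}^ne^{ai}\partial_y\psi(s,X_i^n)\,dB_i+pe^{ak}\partial_y\psi(s,X^n_k)\,dL^n_{k-1}.
\end{equation}
Particles at infinity contribute constants for the functions $\psi$ used below.

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Condition on the configuration. A block of a larger system is itself a finite system, whose lowest driving path gains a nondecreasing term and whose highest gains a nonincreasing term. By the second comparison result, the increments of $L^n_j$ increase with $n$. Local uniform convergence thus follows once $\sup_n\EE L^n_j(t)<\infty$.

Fix $t>0$ and $j$ with $x_j$ finite. Let $k\le j$ with $x_k$ finite, and let $v>0$. For $\psi(s,y)=\PP(y+B_0(t-s)<x_k-v)$, the sum in \eqref{eq:cancel} is a supermartingale. Since $x_i-x_k\ge(x_i-x_j)^+$ for $i\ge k$,
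\[
e^{ak}\,\PP(X^n_k(t)<x_k-v)\le e^{-v^2/2t}\sum_{i\in\ZZ}e^{ai}e^{-((x_i-x_j)^+)^2/2t}.
\]
The series converges because $x_i/\sqrt i\to\infty$. Hence $\EE(x_k-X^n_k(t))^+$ grows at most linearly in $|k|$, uniformly in $n$. The required bound now follows from the identity
\[
qL^n_j(t)=\sum_{k\le j}e^{a(k-j)}\big(x_k+B_k(t)-X^n_k(t)\big),
\]
where $k$ runs over the particles of $X^n$ at finite positions.

The equation, the ordering and the relation $\int(X_{i+1}-X_i)\,dL_i=0$ pass to the limit. If $x\le x'$, the first comparison result, applied to the labels at which both are finite, gives $X^n\le X'^{\,n}$.
\end{proof}

\section{Preliminary estimates on the Hopf--Cole field}\label{sec:prelim}

\subsection{Reductions}

It suffices to treat deterministic initial data. Indeed, any sequence $\eps_n\to0$ has a subsequence along which the initial profiles and the countably many tight variables in the hypotheses (take $1/c,R\in\mathbb N$) converge jointly in law. By Skorokhod's theorem we may assume that they converge almost surely. We then condition on the initial data and use bounded convergence. This also covers $\OP$ statements, since $Z_n=\OP(1)$ means that $\PP(|Z_n|>K_n)\to0$ whenever $K_n\to\infty$.

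So from now on the data are deterministic, and each $\OP$ in the hypotheses is an ordinary bound. Let $\TT=[0,\infty)$ when proving part (ii) of either theorem, and $\TT=(0,\infty)$ otherwise. The letters $Q,Q'$ denote compact rectangles in $\TT\times\RR$, and $Q\Subset Q'$ means that $Q'$ is a relative neighborhood of $Q$. The horizon $T$ is fixed, and large enough to contain the rectangles in use.

Next we truncate. Move each particle with $x_i>\log A$ to $+\infty$, and each particle with $x_i<-\log A$ to $-\log A$. From now on $X$ denotes the system started from this configuration, and $G$ denotes its field \eqref{eq:G}. We keep $\cG^\eps$ for the original field. Then $G\le\cG^\eps$, and the two agree at time zero on $[-\log A,\log A]$. Consequently
\begin{equation}\label{eq:init}
\int\omega_c\,(\cG^\eps-G)(0,y)\,dy\le CA^{-10},\qquad \int G(0,y)\,dy\le Ce^{\log^2A}.
\end{equation}
The second bound uses the following fact, valid for both fields:
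\begin{equation}\label{eq:mono}
x\mapsto e^{Ax}G(t,x)\ \text{ is nondecreasing}.
\end{equation}
The truncated system has no particles with large labels, so $G(t,x)\le C_\eps e^{-Ax}$ for $t\le T$.

Put $g(t,\cdot)=p_t*G(0,\cdot)$. By Assumption~\ref{as}, $g(t,x)\to p_t*\mu(x)$ uniformly on each $Q$. For bounded $\tau$ we have $p_\tau*\omega_c\le\omega_{c'}$ and $p_\tau^2*\omega_c\le C\tau^{-1/2}\omega_{c'}$. Minkowski's inequality then gives
\begin{equation}\label{eq:gL2}
\int g(t,x)^2\omega_c(x)\,dx\le Ct^{-1/2}\qquad\text{for every }c>0,\quad t\le T+1 .
\end{equation}

We will use the standard heat kernel bounds
\begin{equation}\label{eq:ker}
\|P_z-P_{z'}\|_{L^2}^2\le C|z-z'|^{1/2},\qquad\|P_z^\delta-P_z\|_{L^2}^2\le C\ell,\qquad\|\partial_yP_z^\delta\|^2_{L^2}\le C/\ell .
\end{equation}
The first also holds for $P^\delta$. If $Q\Subset Q'$, $(t,x)\in Q$, $(s,y)\notin Q'$, $0\le s<t$ and $\delta'\in[0,1]$, then
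\begin{equation}\label{eq:far}
p_{t-s+\delta'}(x-y)\ \text{ and each of its derivatives is bounded by }C\omega_c(y).
\end{equation}

\subsection{Martingale representation}

Let $Y_i(s)=X_i(s)+As$ and $w_i(s)=\kappa_\eps(1-e^{-a})e^{ai-AY_i(s)+A^2s/2}$. Summing over particles at finite positions, define
\[
\int F\,dM=-\sum_i\int w_i(s)F(s,Y_i(s))\,dB_i(s),\qquad
\nu_s=\sum_iw_i^2\,\delta_{Y_i},\qquad\pi_s=A^{-1}\sum_iw_i\,\delta_{Y_i}.
\]
Thus $\langle\int F\,dM\rangle=\iint F^2\,d\nu_s\,ds$. Let $\beta^2=2A\tanh(a/2)$, so that $\beta=\sigma+O(A^{-2})$, and put $\lambda_s(dy)=\beta^2G(s,y)^2dy$.

\begin{lemma}\label{lem:rep}
\begin{enumerate}
\item For $\delta'>0$,
\begin{equation}\label{eq:mild}
p_{\delta'}*G(t,\cdot)(x)=g(t+\delta',x)+\int_0^t\!\!\int p_{t-s+\delta'}(x-y)\,M(ds,dy).
\end{equation}
For almost every $(t,x)$ this also holds with $\delta'=0$.
\item With $d$ denoting the spatial Stieltjes differential,
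\begin{equation}\label{eq:nu}
\nu_s=\lambda_s+\frac{\beta^2}{2A}\,d(G^2),\qquad\pi_s=G\,dy+\frac1A\,dG,\qquad\nu_s\le\sigma^2G\,\pi_s .
\end{equation}
\item For every $c>0$, $\sup_{t\le T}\int\omega_c\,G\,dy=\OP(1)$ and $\sup_{t\le T}\int\omega_c\,(\cG^\eps-G)\,dy=\OP(A^{-10})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing a geometric series gives, for $k=1,2$,
\begin{equation}\label{eq:geo}
G(s,y)^k=\kappa_\eps^k(1-e^{-ka})\,e^{-kAy+kA^2s/2}\sum_ie^{kai}\one\{Y_i(s)\le y\}.
\end{equation}
Differentiating in $y$ gives the two identities in (ii). The inequality follows from $w_i\le aG(s,Y_i)$ and $aA=\sigma^2$.

For $s<S$, completing the square in \eqref{eq:geo} gives
\[
p_{S-s}*G(s,\cdot)(x)=\kappa_\eps(1-e^{-a})\sum_ie^{ai}\psi(s,X_i(s)),
\]
where $\psi(s,y)=e^{-Ax+A^2S/2}\,\PP(y+B_0(S-s)\le x-AS)$. This function solves the backward heat equation, and $\partial_y\psi(s,X_i)=-e^{-AY_i+A^2s/2}p_{S-s}(x-Y_i)$.

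Apply \eqref{eq:cancel} with $k=-n$ and $S=t+\delta'$. On $[0,t]$ both $\psi$ and $\partial_y\psi$ are bounded, and the weights $e^{ai}$ of the particles present are summable. Letting $n\to\infty$ proves \eqref{eq:mild}. For $S=t$, the bounded martingale above converges to $G(t,x)$ as $s\uparrow t$, unless $x$ is one of the countably many $Y_i(t)$. This proves (i).

For (iii), take $x=0$ and $S$ so large that $\omega_c\le Cp_{S-s}$ for $s\le T$. The first bound is the maximal inequality for nonnegative martingales. For the second, subtract the weighted sum over $|i|\le n$ for the truncated finite system from the one for the original finite system. The difference is a martingale with nonnegative summands. With the prefactor $\kappa_\eps(1-e^{-a})$, its mean is at most $CA^{-10}$ by \eqref{eq:init}. Apply the maximal inequality, and then Fatou's lemma as $n\to\infty$.
\end{proof}

By \eqref{eq:mono}, $\cG^\eps(t,x)\le e^{A\ell}\ell^{-1}\int_x^{x+\ell}\cG^\eps(t,y)\,dy$. So part (iii) gives, uniformly on each $Q$,
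\begin{equation}\label{eq:untrunc}
G(t,x)\le\cG^\eps(t,x)\le e^\eta\sup_{x\le y\le x+\ell}G(t,y)+\OP(A^{-8}).
\end{equation}
This will transfer our results from $G$ to $\cG^\eps$.

\subsection{Moment bounds and continuity estimates}

Put $V(z)=\int P_z^\delta\,dM$, so that $p_\delta*G=g(\cdot+\delta,\cdot)+V$.

\begin{lemma}\label{lem:mom}
Fix $r\ge2$ and let $m(t,x)=\|G(t,x)\|_r^2$. For all $c>0$, $t\le T$ and $Q$,
\begin{equation}\label{eq:mom}
\int m(t,x)\omega_c(x)\,dx\le Ct^{-1/2},\qquad\sup_Qm\le C .
\end{equation}
Moreover $\|\int\omega_c\,d\nu_t\|_{r/2}\le Ct^{-1/2}$.
\end{lemma}

By \eqref{eq:umom} and the proof of \eqref{eq:gL2}, the SHE solutions from $\mu$ and from $f^\eps$ also satisfy \eqref{eq:mom}.

\begin{lemma}\label{lem:cont}
Let $F$ be a predictable field satisfying \eqref{eq:mom} for all $r$. Let $Z$ be any of $V$, $\ell\,\partial_xV$ and $\cI(F)$. Then for $r\ge2$ and $z,z'\in Q$,
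\[
\|Z(z)\|_r\le C,\qquad\|Z(z)-Z(z')\|_r\le C|z-z'|^{1/8}.
\]
In addition, $p_\delta*G$ is tight in $C(Q)$ and $\sup_Q|G-p_\delta*G|=\oP(1)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mom}]
Integrate by parts in \eqref{eq:nu}, and use the Burkholder--Davis--Gundy (BDG) and Minkowski inequalities. For a deterministic kernel $k$ that is smooth in $y$ with Gaussian decay, we get
\begin{equation}\label{eq:bdg}
\Big\|\int k\,dM\Big\|_r^2\le C\iint m\,\big(k^2+A^{-1}|k\,\partial_yk|\big)\,dy\,ds .
\end{equation}
By \eqref{eq:mono}, $G\le C\,p_{A^{-2}}*G$. For $\tau\ge A^{-2}$ we also have $p_\tau^2+A^{-1}|p_\tau p_\tau'|\le C\tau^{-1/2}p_\tau$. Writing $\phi_t=g(t+A^{-2},\cdot)^2$ and $m_t=m(t,\cdot)$, we obtain from \eqref{eq:mild}
\[
m_t\le C\phi_t+C\int_0^t(t-s)^{-1/2}\,p_{t-s+A^{-2}}*m_s\,ds .
\]
Iterate this inequality. Since $m\le C_\eps e^{-2Ax}$, the $n$th remainder is at most $C_\eps C^ne^{-2Ax}/\Gamma(n/2)$, which tends to zero. Hence
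\begin{equation}\label{eq:series}
m_t\le C\phi_t+\sum_{n\ge1}\frac{C^n}{\Gamma(n/2)}\int_0^t(t-s)^{n/2-1}\,p_{t-s+nA^{-2}}*\phi_s\,ds .
\end{equation}

Suppose $n\le A^2$. By \eqref{eq:gL2}, the convolution in \eqref{eq:series} has integral at most $Cs^{-1/2}$ against $\omega_c$. It is also at most $Cs^{-1/2}$ when $(t,x)\in Q$. To see this, use the boundedness of $\phi$ on some $Q'\Supset Q$, and \eqref{eq:far} outside $Q'$.

For $n>A^2$, the convolution is at most $\|\phi_s\|_{L^1}\le Ce^{2\log^2A}s^{-1/2}$, by \eqref{eq:init}. These terms are negligible, since $e^{2\log^2A}\sum_{n>A^2}C^n/\Gamma(n/2)\to0$. Summing proves \eqref{eq:mom}. The last assertion follows by integrating by parts in \eqref{eq:nu}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cont}]
Take $Q'\Supset Q$ and $k=P^\delta_z-P^\delta_{z'}$, with $t\le t'$. Outside $Q'$, \eqref{eq:far} gives $|k|\le C(|z-z'|+\one_{[t,t']}(s))\omega_c(y)$. Using \eqref{eq:ker} inside $Q'$, and \eqref{eq:mom} in both regions, we find
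\[
\iint m\,k^2\le C|z-z'|^{1/2},\qquad\iint m\,(\partial_yk)^2\le C/\ell\le CA^2 .
\]
The increment bound for $V$ follows from \eqref{eq:bdg} and Cauchy--Schwarz. The same proof applies to $\ell\,\partial_xV$, because $\ell p_\delta'$ is bounded in $L^1$ and $\ell^2\|\partial_y^2P_z^\delta\|^2_{L^2}\le C/\ell$. For $\cI(F)$ there is no derivative term. Taking a single kernel instead of a difference gives the one-point bounds. Tightness follows from Kolmogorov's criterion.

Finally let $v=A^{-3/2}$, so that $Av\to0$ and $v/\ell\ge A^{1/4}$. By \eqref{eq:mono} and Lemma~\ref{lem:rep}(iii), uniformly on $Q'$,
\[
(1-o(1))\,G(t,x-v)\le p_\delta*G(t,x)\le(1+o(1))\,G(t,x+v)+\oP(1).
\]
Together with the tightness of $p_\delta*G$, this proves the last assertion.
\end{proof}

\section{Construction of the white noise and convergence}\label{sec:coupling}

\subsection{The dyadic coupling}

For $\theta\in[0,1)$, let $\mathcal D_\theta$ be the family of intervals $\theta+(k2^{-j},(k+1)2^{-j}]$ with $j\ge0$ and $k\in\ZZ$. For $I\in\mathcal D_\theta$, let $y_I$ be its left endpoint and $I_-,I_+$ its left and right halves. The letter $U$ is reserved for members of length one. For a locally finite measure $\nu$, the Haar coefficients of $\vp\in L^2(\nu)$ are
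\begin{equation}\label{eq:haar}
\bar c_U^{\,\nu}(\vp)=\frac{\int_U\vp\,d\nu}{\sqrt{\nu(U)}},\qquad
c_I^\nu(\vp)=\sqrt{\frac{\nu(I_+)}{\nu(I_-)\nu(I)}}\int_{I_-}\vp\,d\nu-\sqrt{\frac{\nu(I_-)}{\nu(I_+)\nu(I)}}\int_{I_+}\vp\,d\nu .
\end{equation}
A coefficient is zero if one of its denominators vanishes. By martingale convergence, the squares of the coefficients sum to $\int\vp^2d\nu$ for each $\theta$. Regarded as functions of $\theta$, they therefore define an isometry $\mathsf C^\nu$ from $L^2(\nu)$ into the fixed space $L^2([0,1);l^2)$.

For the pair $(\nu,\lambda)=(\nu_s,\lambda_s)$, put $\Lambda_I=c_I^\nu-c_I^\lambda$. Let $\Lambda^U\vp$ be the vector with entries $(\bar c_U^{\,\nu}-\bar c_U^{\,\lambda})(\vp)$ and $\Lambda_I\vp$, $I\subset U$. Define
\[
\mathcal E_s(\vp)=\|\mathsf C^{\nu_s}\vp-\mathsf C^{\lambda_s}\vp\|^2=\int_0^1\sum_{U\in\mathcal D_\theta}|\Lambda^U\vp|^2\,d\theta .
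\]

\begin{lemma}\label{lem:W}
On an extension of the filtered space there is a white noise $W$ such that, whenever both integrals are defined,
\[
\Big\langle\int k\,dM-\beta\int kG\,dW\Big\rangle=\int\mathcal E_s(k(s,\cdot))\,ds .
\]
\end{lemma}

\begin{proof}
The maps $\mathsf J_s\vp=(-w_i\vp(Y_i))_i$ and $\mathsf K_s\vp=\beta G(s,\cdot)\vp$ are isometries $L^2(\nu_s)\to l^2$ and $L^2(\lambda_s)\to L^2(\RR)$. Hence
\[
\mathsf T_s=\mathsf J_s(\mathsf C^{\nu_s})^*\mathsf C^{\lambda_s}\mathsf K_s^*:L^2(\RR)\to l^2
\]
is a contraction. It is predictable, as one sees from \eqref{eq:haar} and the formulas $\int_I\mathsf J_s^*v\,d\nu_s=-\sum_{Y_i\in I}w_iv_i$ and $\int_I\mathsf K_s^*f\,d\lambda_s=\beta\int_IGf\,dy$. Adjoin an independent white noise $W'$ and set, for $f\in L^2(\RR)$,
\[
W_t(f)=\sum_i\int_0^t(\mathsf T_sf)_i\,dB_i(s)+\int_0^t\!\!\int\big((1-\mathsf T_s^*\mathsf T_s)^{1/2}f\big)(y)\,W'(ds,dy).
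\]
This is a continuous martingale, linear in $f$, with bracket $t\|f\|^2_{L^2}$. By L\'evy's theorem $W$ is a white noise for the enlarged filtration. In particular it is independent of $\cF_0$. The cross variation of $\int k\,dM$ and $\beta\int kG\,dW$ has density $(\mathsf J_sk,\mathsf T_s\mathsf K_sk)=(\mathsf C^{\nu_s}k,\mathsf C^{\lambda_s}k)$. Expanding the square completes the proof.
\end{proof}

We use this $W$ from now on.

\subsection{Hellinger estimates}

For an interval $J$ let $H(J)=(\sqrt{\nu(J)}-\sqrt{\lambda(J)})^2$. This quantity is subadditive over disjoint intervals, and
\begin{equation}\label{eq:H}
H(J)\le\min\Big\{|\nu(J)-\lambda(J)|,\ \frac{|\nu(J)-\lambda(J)|^2}{\lambda(J)}\Big\}.
\end{equation}
A point $y\in I$ and the midpoint of $I$ cut $I$ into three intervals. Let $H_I(y)$ be the sum of $H$ over these three, and put $h_I=\int_IH_I(y)\,dy$.

\begin{lemma}\label{lem:haar}
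For $\vp\in C^1(\RR)$,
\begin{equation}\label{eq:smooth}
|\Lambda_I\vp|^2\le C|I|\,h_I\sup_I|\vp'|^2,\qquad|\Lambda^U\vp|^2\le C\sup_U(\vp^2+\vp'^2)\sum_{I\subset U}|I|\,h_I .
\end{equation}
Moreover, for each $c>0$ there is $c'>0$ such that
\begin{equation}\label{eq:plancherel}
\int_0^T\!\!\int|\Lambda^Up_\tau(x-\cdot)|^2\omega_c(x)\,dx\,d\tau\le C\omega_{c'}(y_U)\sum_{I\subset U}h_I .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:hell}
For $c>0$ and $d=2^{-j}\le1$, let $\Sigma_c(d)=\int_0^T\!\int_0^1\sum_{I\in\mathcal D_\theta,\,|I|=d}\omega_c(y_I)\,h_I\,d\theta\,ds$. Then $\EE\,\Sigma_c(d)\le C\min\{d,\ell\}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:haar}]
The coefficient $c_I^\nu(\one_{(-\infty,y]})$ vanishes unless $y\in I$. For $y\in I$, let $v_1,v_2,v_3$ be the square roots of the $\nu$-masses of the three pieces, from left to right. If $y\in I_-$, the coefficient equals
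\[
\frac{v_1^2}{\sqrt{v_1^2+v_2^2}}\cdot\frac{v_3}{|v|}.
\]
If $y\in I_+$, the same formula holds with $v_1$ and $v_3$ exchanged. The first factor is Lipschitz and at most $|v|$. The second is at most $1$ and has gradient at most $1/|v|$. So the coefficient is a Lipschitz function of $v$. The top coefficient $\bar c_U^{\,\nu}(\one_{(-\infty,y]})$ has the form of the first factor, evaluated on the two pieces of $U$ cut by $y$.

Let $\mathbf d(y)=\Lambda^U\one_{(-\infty,y]}$ for $y\in U$. We have shown that the square of its entry at $I$ is at most $CH_I(y)\one_I(y)$, and that the square of its top entry is at most $CH_U(y)$. Also $|\Lambda^U1|^2=H(U)\le h_U$. Now
\[
\Lambda^U\vp=\vp(y_U+1)\,\Lambda^U1-\int_U\vp'(y)\,\mathbf d(y)\,dy ,
\]
and Cauchy--Schwarz in each entry gives \eqref{eq:smooth}.

For $\vp=p_\tau(x-\cdot)$, the first term satisfies \eqref{eq:plancherel} because $p_\tau^2*\omega_c\le C\tau^{-1/2}\omega_{c'}$. The second term is $p_\tau'*(\mathbf d\one_U)(x)$. By Plancherel's theorem,
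\[
\int_0^\infty\!\!\int|p_\tau'*(\mathbf d\one_U)|^2\,dx\,d\tau=\int_U|\mathbf d|^2\le C\sum_{I\subset U}h_I .
\]
Use this on the set $|x-y_U|\le2+|y_U|/2$, where $\omega_c(x)\le C\omega_{c'}(y_U)$. For all other $x$, use the bound $|p'_\tau(x-y)|\le C\omega_{c'}(y_U)$, valid for $y\in U$ and $\tau\le T$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hell}]
\emph{Step 1: increments.} For $|v|\le1$,
\[
\int_0^T\!\!\int|p_\tau(x+v-y)-p_\tau(x-y)|^2\omega_c(x)\,dx\,d\tau\le C\omega_{c'}(y)\int_0^T\min\{\tau^{-1/2},v^2\tau^{-3/2}\}\,d\tau\le C|v|\omega_{c'}(y).
\]
Insert this in \eqref{eq:mild} with $\delta'=0$. Use Minkowski's inequality for the initial term, and the It\^o isometry with Lemma~\ref{lem:mom} for the stochastic term. This gives
\begin{equation}\label{eq:incr}
\EE\,\|G(\cdot,\cdot+v)-G\|_{c,T}^2\le C|v| .
\end{equation}

\emph{Step 2: a pathwise bound.} Fix $s$, omit it from the notation, and put
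\[
\mathsf e(y)=\int_{1/(2A)\le|v|\le1}\frac{|G(y+v)-G(y)|^2}{v^2}\,dv .
\]
Let $J=(y,y+v]$ with $0<v\le1$, and let $\Delta=|G(y+v)-G(y)|$. We claim that
\begin{equation}\label{eq:Hpath}
H(J)\le CA^{-2}\big(\Delta^2/v+\mathsf e(y)+\mathsf e(y+v)\big).
\end{equation}
Let $S$ be the larger of $G(y)$ and $G(y+v)$, attained at the endpoint $y^*$. We may assume $S>0$. By \eqref{eq:nu}, $|\nu(J)-\lambda(J)|\le CS\Delta/A$. Put $v_0=32S^{-2}\int_JG^2$. Then \eqref{eq:H} gives
\[
H(J)\le C\min\{S\Delta/A,\ \Delta^2/(A^2v_0)\}.
\]
This proves the claim if $v_0\ge v$.

Suppose $v_0<v\le1/A$. By \eqref{eq:mono}, $G\ge G(y)/e$ on $J$, which forces $G(y)<S/2$. Thus $S\le2\Delta$ and $H(J)\le C\Delta^2/A\le C\Delta^2/(A^2v)$.

In the remaining case, $v_1=\max\{v_0,1/A\}<v$ and $H(J)\le CS^2/(A^2v_1)$. By Chebyshev's inequality, $J\cap\{G\ge S/2\}$ has measure at most $v_1/8$. So among the points of $J$ at distance between $v_1/2$ and $v_1$ from $y^*$, a set of measure at least $3v_1/8$ satisfies $|G-G(y^*)|\ge S/2$. Hence $\mathsf e(y^*)\ge cS^2/v_1$, and \eqref{eq:Hpath} follows.

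\emph{Step 3: averaging.} By \eqref{eq:incr}, $\EE\int_0^T\!\int\mathsf e\,\omega_c\,dy\,ds\le C\log A$. Therefore
\begin{equation}\label{eq:Hmean}
\EE\int_0^T\!\!\int H((y,y+v])\,\omega_c(y)\,dy\,ds\le C\min\{v,\ell\}.
\end{equation}
The bound by $\ell$ comes from \eqref{eq:Hpath}. The bound by $v$ comes from $H\le\nu+\lambda$ and Lemma~\ref{lem:mom}. Finally, $\int_0^1\sum_{|I|=d}F(y_I)\,d\theta=d^{-1}\int F$ for every $F\ge0$. So $\EE\,\Sigma_c(d)$ is at most a constant times an average of quantities of the form \eqref{eq:Hmean}, with $v\le d$ and $c/2$ in place of $c$.
\end{proof}

\subsection{The mean square estimate and convergence}

\begin{proposition}\label{prop:L2}
Let $u^f$ solve \eqref{eq:she} from $f\in\cM$. For each $c>0$ there is $c'>0$ such that
\[
\EE\,\|G-u^f\|_{c,T}^2\le C\eta^2+C\|g-p_\cdot*f\|_{c',T}^2 .
\]
\end{proposition}

\begin{proof}
Let $\mathcal R(z)=\int P_z\,dM-\beta\cI(G)(z)$. By Lemmas~\ref{lem:W}--\ref{lem:hell}, for every $c>0$,
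\[
\EE\,\|\mathcal R\|_{c,T}^2\le C\sum_{j\ge0}\min\{2^{-j},\ell\}\le C\ell\log A=C\eta^2 .
\]
The difference $F=G-u^f$ satisfies $F=F_0+\sigma\cI(F)$ almost everywhere, where
\[
F_0=(g-p_\cdot*f)+(\beta-\sigma)\cI(G)+\mathcal R .
\]
By \eqref{eq:mom}, the middle term has expected squared norm $O(A^{-4})$.

Take $S=T+1+1/c$. Let $\phi(t)=\int\EE F(t,x)^2p_{(S-t)/2}(x)\,dx$, and define $\phi_0$ in the same way from $F_0$. Both are integrable on $[0,T]$. Since $p_\tau^2=(4\pi\tau)^{-1/2}p_{\tau/2}$, the It\^o isometry gives
\[
\phi(t)\le2\phi_0(t)+C\int_0^t(t-s)^{-1/2}\phi(s)\,ds .
\]
Multiply by $e^{-Kt}$ and integrate. For $K$ large the last term is absorbed, so $\int_0^T\phi\le C\int_0^T\phi_0$. The weights $p_{(S-t)/2}$ lie between constant multiples of $\omega_c$ and $\omega_{1/S}$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Let $u$ be the solution from $\mu$ driven by $W$. Its law does not depend on $\eps$, and it is continuous on $\TT\times\RR$ by Lemma~\ref{lem:cont}. The local uniform convergence of $g$, together with \eqref{eq:gL2} for all $c$, gives $\|g-p_\cdot*\mu\|_{c,T}\to0$. So $G-u\to0$ in $L^2(Q)$ in probability.

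By Lemma~\ref{lem:cont}, $p_\delta*G-u$ is tight in $C(Q)$ and uniformly close to $G-u$. Its only limit point is therefore zero, and
\begin{equation}\label{eq:qual}
\sup_Q|G-u|=\oP(1).
\end{equation}
By \eqref{eq:untrunc} the same holds for $\cG^\eps$. It then holds for $p_{\delta_\eps}*\cG^\eps$, since Lemma~\ref{lem:rep}(iii) controls the tails of the convolution.
\end{proof}

\section{Fluctuation estimates on small scales}\label{sec:small}

We now assume the hypotheses of Theorem~\ref{thm:rate}. By \eqref{eq:qual} and the positivity of $u$,
\begin{equation}\label{eq:pos}
\sup_Q\,(G+1/G)=\OP(1)\qquad\text{for every }Q .
\end{equation}
The aim of this section is the following estimate.

\begin{proposition}\label{prop:sup}
For every $Q$, $\sup_Q|V-\sigma\cI(G)|=\OP(\eta)$.
\end{proposition}

We begin with two observations. First, on each $Q$,
\begin{equation}\label{eq:g}
|g(t+\delta,x)-p_t*f^\eps(x)|\le C\eta,\qquad|\partial_xg(t+\delta,x)|\le C\sqrt{\log A}\,(t+\delta)^{-1/4}\le CA .
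\end{equation}
Indeed, the hypotheses give $|g-p_\cdot*f^\eps|\le C\eta$ on $Q$. If $\TT=(0,\infty)$, all derivatives of $g$ are locally bounded, uniformly in $\eps$, and \eqref{eq:g} follows.

If $\TT=[0,\infty)$, choose a smooth compactly supported $\zeta$ equal to $1$ near the spatial section of $Q$. The heat flow of $(1-\zeta)G(0,\cdot)$ has bounded derivatives near $Q$. The function $\zeta G(0,\cdot)$ has increments at most $C\sqrt{(v+\ell)\log A}$ over distance $v$. Integrating this bound against $p_\delta$ and against $|p'_{t+\delta}|$ gives \eqref{eq:g}.

Second, let $\Gamma\subset Q$ be a grid of mesh $A^{-50}$, with at most $CA^{100}$ points. Let $[z]$ be a grid point nearest to $z$. Suppose $Z$ is a field of stochastic integrals with $\|Z(z)-Z(z')\|_r\le C_rA|z-z'|^{1/8}$ for all $r$. Then for any deterministic $\vartheta=\vartheta_\eps>0$, with probability tending to one,
\begin{equation}\label{eq:exp}
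|Z(z)|\le\frac\vartheta2\,\langle Z([z])\rangle+\frac{101\log A}\vartheta+\frac1A\qquad\text{for all }z\in Q .
\end{equation}
On $\Gamma$ this follows from $\EE\exp\{\pm\vartheta Z-\vartheta^2\langle Z\rangle/2\}\le1$ and a union bound. It extends to $Q$ because, by Kolmogorov's criterion, the $\frac1{10}$-H\"older seminorm of $Z$ is $\OP(A)$.

\subsection{The particle density on scale $\ell$}

\begin{lemma}\label{lem:dens}
Uniformly over $s$ and intervals $J=(y,y']$ with $\{s\}\times J\subset Q$,
\[
\nu_s(J)\le\OP(1)(|J|+\ell),\qquad|G(s,y')-G(s,y)|\le\OP(1)\,A(|J|+\ell).
\]
Moreover $\sup_Q|G-p_\delta*G|=\OP(\eta)$.
\end{lemma}

\begin{proof}
Let $D(t,x)=p_\delta*\pi_t(x)$. An interval of length $\ell$ containing $x$ has $\pi_t$-mass at most $C\ell D(t,x)$. By \eqref{eq:nu} and \eqref{eq:pos}, the first two assertions therefore follow from $\sup_QD=\OP(1)$. The third follows from the second and Lemma~\ref{lem:rep}(iii).

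By \eqref{eq:nu},
\[
D=p_\delta*G+A^{-1}\partial_xg(\cdot+\delta,\cdot)+Z,\qquad Z=A^{-1}\partial_xV .
\]
Take $Q'\Supset Q$. By Lemma~\ref{lem:cont}, the bound \eqref{eq:exp} applies to $Z$ on $Q'$, and $\sup_{Q'}D=\OP(A)$. Work on the event that $\sup_{Q'}D\le A^2$ and that $\sup_{Q'}(G+|D-Z|)$ and $\int_0^T\!\int\omega_c\,d\nu_s\,ds$ are at most $K$, for a suitably small $c$. Its probability is close to one when $K$ is large and $\eps$ is small.

Let $v=A^{-1/4}$. Let $D^*(z)$ be the supremum of $D$ over the points of $\TT\times\RR$ within distance $3v$ of $z$, and suppose these points lie in $Q'$. Writing $[z]=(t,x)$, we have
\[
\langle Z([z])\rangle=A^{-2}\int_0^t\!\!\int p'_{t-s+\delta}(x-y)^2\,\nu_s(dy)\,ds .
\]
Where $\max\{t-s,|x-y|\}>v$, the squared kernel is at most $CA\,\omega_c(y)$. This region contributes at most $CK/A$. In the remaining region, intervals of length $\ell$ have $\nu_s$-mass at most $CK\ell D^*(z)$. The kernel varies on scales at least $\ell$, so this region contributes at most
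\[
CKA^{-2}D^*(z)\int_0^\infty(\tau+\delta)^{-3/2}d\tau\le CK\,D^*(z)/\log A .
\]
Thus $\langle Z([z])\rangle\le C_K(1+D^*(z))/\log A$. With $\vartheta=(\log A)/C_K$, \eqref{eq:exp} gives
\[
D(z)\le C_K'+\tfrac12D^*(z).
\]
Starting in $Q$, iterate this $n=\lceil2\log_2A\rceil$ times. Since $nv\to0$, the iteration stays in $Q'$. It gives $\sup_QD\le2C_K'+2^{-n}A^2\le2C_K'+1$.
\end{proof}

\subsection{The coupling error for one heat kernel}

Given a center $x$ and a scale $\rho$, put $\lceil J\rfloor=1+\sup_{y\in J}|y-x|/\rho$. The next lemma is deterministic.

\begin{lemma}\label{lem:local}
Let $\ell\le\rho\le K$ and $U\subset[x-K,x+K]$. Suppose that the density of $\lambda$ lies in $[1/K,K]$ on $U$, and that for some $b\ge0$ and all intervals $J\subset U$,
\begin{equation}\label{eq:hyp}
|\nu(J)-\lambda(J)|\le b\rho\,(|J|/\rho)^{1/4}\lceil J\rfloor^{3/4}+K\ell .
\end{equation}
Then $|\Lambda^Up_{\rho^2}(x-\cdot)|^2\le C_K\,\rho^{-1}\big(b^2+(\ell/\rho)^{3/2}\big)$.
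\end{lemma}

\begin{proof}
Let $\vp=p_{\rho^2}(x-\cdot)$ and $\bar b=b+(\ell/\rho)^{3/4}$. Then
\begin{equation}\label{eq:two}
|\nu(J)-\lambda(J)|\le C\bar b\rho\lceil J\rfloor,\qquad H(J)\le C\bar b^2\rho\,(|J|/\rho)^{-1/2}\lceil J\rfloor^{3/2}.
\end{equation}
For the second inequality, use the second bound in \eqref{eq:H} when the first term of \eqref{eq:hyp} dominates. Otherwise use the geometric mean of the two bounds in \eqref{eq:H}.

Write $\vp$ and $\vp^2$ as mixtures of indicators of intervals centered at $x$. The first inequality in \eqref{eq:two} then gives, for $k=1,2$ and all $J\subset U$,
\begin{equation}\label{eq:layer}
\Big|\int_J\vp^k\,d(\nu-\lambda)\Big|\le C\bar b\rho^{1-k},\qquad\int_J\vp^k\,d\lambda\le C\rho^{1-k}.
\end{equation}
By Parseval's identity, $|\Lambda^U\vp|^2\le2\int_U\vp^2d(\nu+\lambda)\le C(1+\bar b)/\rho$. We may therefore assume that $\bar b$ is smaller than a constant depending on $K$.

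Call $I$ \emph{central} if $|I|>\rho$ and $\operatorname{dist}(x,I)<|I|$. There are at most three central intervals of each length. For these, \eqref{eq:two} gives $\nu(I_\pm)=(1+O(\bar b))\lambda(I_\pm)$. So the square root factors in \eqref{eq:haar} are $O(|I|^{-1/2})$, and those for $\nu$ and $\lambda$ differ by $O(\bar b|I|^{-1/2})$. By \eqref{eq:layer}, $|\Lambda_I\vp|^2\le C\bar b^2/|I|$. These bounds sum to at most $C\bar b^2/\rho$. The same argument bounds the square of the top entry by $C\bar b^2$.

If $I$ is not central, then $\operatorname{dist}(x,I)/\rho\ge\lceil I\rfloor/2-1$. Hence $\lceil I\rfloor^{3/2}\sup_I|\vp'|^2\le C\rho^{-4}e^{-\lceil I\rfloor}$. Integrating \eqref{eq:two} over the cut point gives $h_I\le C\bar b^2\rho^{3/2}|I|^{1/2}\lceil I\rfloor^{3/2}$. So \eqref{eq:smooth} yields
\[
|\Lambda_I\vp|^2\le C\bar b^2\rho^{-1}(|I|/\rho)^{3/2}e^{-\lceil I\rfloor}.
\]
Finally, $\sum_{|I|=d}e^{-\lceil I\rfloor}\le C(\rho/d)e^{-d/4\rho}$, and the sum of $(d/\rho)^{1/2}e^{-d/4\rho}$ over dyadic $d$ is bounded.
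\end{proof}

\subsection{Summing the oscillations over scales}

Fix a rectangle $Q'$ and a constant $K$. Let $E_s$ be the event that $p_\delta*(\one_{Q'}\nu_s)\le K$ on $\RR$. Put $\widetilde M=\one_{Q'}\one_{E_s}M$ and $\Phi(z)=\int P^\delta_z\,d\widetilde M$. By Jensen's inequality, every deterministic kernel $k$ satisfies
\begin{equation}\label{eq:sub}
\Big\langle\int(p_\delta*k)\,d\widetilde M\Big\rangle\le K\|k\|_{L^2}^2 .
\end{equation}
For $z=(t,x)$ and $s\le t$, let $\rho_s=\sqrt{t-s+\delta}$. With center $x$ and scale $\rho_s$, define the seminorm
\[
\chi_{z,s}(F)=\sup_{J=(y,y']}\frac{|F(s,y')-F(s,y)|}{\rho_s^{1/2}(|J|/\rho_s)^{1/4}\lceil J\rfloor^{3/4}} .
\]

\begin{lemma}\label{lem:squares}
There is a constant $C_K$ such that, with probability tending to one,
\[
\int_0^t\chi_{z,s}(\Phi)^2\,\frac{ds}{\rho_s^2}\le C_K\log A\qquad\text{for all }z=(t,x)\in\Gamma .
\]
\end{lemma}

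\begin{proof}
Fix $z$. The sets $\cS_i=\{s\in[0,t]:2^{-i-1}<\rho_s\le2^{-i}\}$, $i\in\ZZ$, are consecutive time intervals. At most $C\log A$ of them are nonempty. Define $\Phi_i$ like $\Phi$, but with $\widetilde M$ restricted to times in $\cS_i$. For $s\in\cS_j$ we have $\Phi(s,\cdot)=\sum_{i\le j}\Phi_i(s,\cdot)$.

Let $s\in\cS_j$. By \eqref{eq:sub}, the quadratic variation of $\Phi_i(s,y)-\Phi_i(s,y')$ is at most $C|y-y'|$. If $i\le j-2$, it is also at most $C2^i|y-y'|^2$. This is because $\cS_i$ has length at most $4^{-i}$ and lies at distance at least $c4^{-i}$ from $s$.

Let $Z(v)=\rho_s^{-1/2}\Phi_i(s,x+\rho_sv)$, and let $\|\cdot\|_{r,i}$ be the $L^r$ norm conditional on $\cF_{\inf\cS_i}$. A continuous martingale with bounded bracket is sub-Gaussian. Taking the geometric mean of the two bounds when $i\le j-2$, we obtain for all $i\le j$, $k\ge0$ and $r\ge8$
\[
\|Z(v)-Z(v')\|_{r,i}\le C\sqrt r\,2^{(i-j)/4}\,2^{k/4}|v-v'|^{1/2},\qquad|v|,|v'|\le2^k .
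\]
Let $[Z]_k$ be the $\frac14$-H\"older seminorm of $Z$ on $[-2^k,2^k]$. The Garsia--Rodemich--Rumsey inequality gives, with an absolute constant,
\[
[Z]_k^8\le C\iint_{[-2^k,2^k]^2}\frac{|Z(v)-Z(v')|^8}{|v-v'|^4}\,dv\,dv' .
\]
By Minkowski's inequality, $\|[Z]_k\|_{r,i}\le C\sqrt r\,2^{(i-j)/4}2^{k/2}$. Since $\chi_{z,s}(\Phi_i)\le C\sum_{k\ge0}2^{-3k/4}[Z]_k$, it follows that
\begin{equation}\label{eq:chi}
\|\chi_{z,s}(\Phi_i)\|_{r,i}\le C\sqrt r\,2^{(i-j)/4}.
\end{equation}

By Cauchy--Schwarz, the integral in the lemma is at most $C\sum_i\xi_i$, where
\[
\xi_i=\sum_{j\ge i}2^{(j-i)/4}\int_{\cS_j}\chi_{z,s}(\Phi_i)^2\,\frac{ds}{\rho_s^2}.
\]
The variable $\xi_i$ is measurable at the right endpoint of $\cS_i$. Since $\int_{\cS_j}\rho_s^{-2}ds\le\log4$, \eqref{eq:chi} gives $\|\xi_i\|_{r,i}\le Cr$. Hence $\EE[e^{c\xi_i}\mid\cF_{\inf\cS_i}]\le2$ for some $c>0$. Successive conditioning gives $\EE\exp\{c\sum_i\xi_i\}\le2^{C\log A}$. Markov's inequality and a union bound over $\Gamma$ complete the proof.
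\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sup}]
Let $Z=V-\sigma\cI(G)$. By Lemma~\ref{lem:cont} and \eqref{eq:exp} with $\vartheta=A$, it suffices to show that $\max_{z\in\Gamma}\langle Z(z)\rangle=\OP(\ell)$. Lemma~\ref{lem:W} gives
\[
\langle Z(z)\rangle\le2\int_0^t\mathcal E_s(P_z^\delta(s,\cdot))\,ds+2\iint(\beta P_z^\delta-\sigma P_z)^2G^2\,dy\,ds .
\]
The last term is $\OP(\ell)$ uniformly on $Q$. This follows from \eqref{eq:ker} and \eqref{eq:pos} near $Q$, and from \eqref{eq:far} and \eqref{eq:mom} elsewhere.

We may take $Q=[t_0,t_1]\times[-R,R]$. Let $Q_1=[t_0/2,t_1]\times[-R-2,R+2]$. Split the sum defining $\mathcal E_s$ according to whether $\{s\}\times U\subset Q_1$. By \eqref{eq:far} and \eqref{eq:smooth}, the pairs $(s,U)$ that fail this condition contribute at most $C\sum_{j\ge0}2^{-j}\Sigma_c(2^{-j})$. This bound does not depend on $z$, and it is $\OP(\ell)$ by Lemma~\ref{lem:hell}.

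For the other pairs, take $Q'\Supset Q_1$ and put $V^{\rm out}(z)=\int P_z^\delta(1-\one_{Q'})\,dM$. By \eqref{eq:far}, BDG and the last assertion of Lemma~\ref{lem:mom}, the field $\partial_xV^{\rm out}$ is bounded and $\frac14$-H\"older on $Q_1$ in every $L^r(\PP)$, uniformly in $\eps$. Hence $\sup_{Q_1}|\partial_xV^{\rm out}|=\OP(1)$. Combining this with \eqref{eq:pos} and Lemma~\ref{lem:dens}, we may choose $K$ so that the following hold with probability close to one:
\[
E_s\text{ occurs for all }s,\qquad G+G^{-1}+|\partial_xV^{\rm out}|+\eta^{-1}|G-p_\delta*G|\le K\ \text{ on }Q_1 .
\]
On this event, $G=\Phi+g(\cdot+\delta,\cdot)+V^{\rm out}+O(\eta)$ on $Q_1$.

By \eqref{eq:nu}, $|\nu_s(J)-\lambda_s(J)|$ is at most $C/A$ times the absolute increment of $G$ over $J$. We have $\eta/A=\ell$ and $|J|\le C\rho_s(|J|/\rho_s)^{1/4}\lceil J\rfloor^{3/4}$. Using \eqref{eq:g}, we see that \eqref{eq:hyp} holds, with a larger constant in place of $K$, for $\rho=\rho_s$ and
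\[
b=C\big(A^{-1}\rho_s^{-1/2}\chi_{z,s}(\Phi)+\ell^{1/2}s^{-1/4}\big).
\]
Only boundedly many $U$ are involved for each $\theta$. By Lemma~\ref{lem:local}, these pairs contribute at most
\[
C\int_0^t\Big(\frac{\chi_{z,s}(\Phi)^2}{A^2\rho_s^2}+\frac{\ell}{\sqrt{s(t-s)}}+\frac{\ell^{3/2}}{\rho_s^{5/2}}\Big)ds .
\]
By Lemma~\ref{lem:squares}, with probability tending to one the first term integrates to at most $C\ell$ for all $z\in\Gamma$. The second integrates to at most $\pi\ell$, and the third to at most $4\ell^{3/2}\delta^{-1/4}=4\ell$.
\end{proof}

\section{Uniform closeness and optimality}\label{sec:final}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:rate}(i) and (ii)]
Let $F=G-u^\eps$. Then $F=F_1+\sigma\cI(F)$, where
\[
F_1=(G-p_\delta*G)+\big(g(\cdot+\delta,\cdot)-p_\cdot*f^\eps\big)+\big(V-\sigma\cI(G)\big).
\]
By Lemma~\ref{lem:dens}, \eqref{eq:g} and Proposition~\ref{prop:sup}, $\sup_Q|F_1|=\OP(\eta)$ for every $Q$. By \eqref{eq:f}, \eqref{eq:init} and Minkowski's inequality, $\|g-p_\cdot*f^\eps\|_{c,T}\le C\eta$. So Proposition~\ref{prop:L2} gives $\|F\|_{c,T}=\OP(\eta)$ for every $c$. We now raise the local integrability exponent in finitely many steps.

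Suppose $\|F\|_{L^k(Q')}=\OP(\eta)$ for every $Q'$; this holds for $k=2$. Fix $Q\Subset Q'$. Let $\widetilde F$ equal $F$ until the first time $t$ at which $\|F\one_{[0,t]}\|_{L^k(Q')}+\|F\|_{c,t}$ reaches $K\eta$, and zero afterwards. For large $K$, with probability close to one, $\cI(\widetilde F)=\cI(F)$ on $Q$. For $c$ small, \eqref{eq:far} gives
\[
\langle\cI(\widetilde F)(z)\rangle\le\iint_{Q'}P_z^2\widetilde F^2+CK^2\eta^2,\qquad z\in Q .
\]

Let $k\le4$ and $1/k'=1/k-1/8$. The function $(\tau,y)\mapsto p_\tau(y)^2$ belongs to $L^{4/3}([0,T]\times\RR)$. By Young's inequality, the right side above has $L^{k'/2}(Q)$ norm at most $CK^2\eta^2$. BDG then gives $\EE\|\cI(\widetilde F)\|_{L^{k'}(Q)}^{k'}\le C(K\eta)^{k'}$. Hence $\|F\|_{L^{k'}(Q)}=\OP(\eta)$. Three such steps lead from $k=2$ to $k=8$.

For $k=8$ we use the heat kernel bound $\|P_z-P_{z'}\|_{L^{8/3}}\le C|z-z'|^{1/16}$. Outside $Q'$ we have $|P_z-P_{z'}|\le C|z-z'|\omega_c$, because $P_z$ is smooth away from its pole. H\"older's inequality and BDG give
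\[
\|\cI(\widetilde F)(z)\|_r\le C_rK\eta,\qquad\|\cI(\widetilde F)(z)-\cI(\widetilde F)(z')\|_r\le C_rK\eta\,|z-z'|^{1/16}
\]
for all $r$. By Kolmogorov's criterion, $\sup_Q|F|=\OP(\eta)$.

Finally, \eqref{eq:untrunc} and Lemma~\ref{lem:dens} give $\sup_Q|\cG^\eps-G|=\OP(\eta)$. By \eqref{eq:pos} we may take logarithms, which proves \eqref{eq:rate}.
\end{proof}

\subsection{The lower bound}

We approximate small increments of the SHE by Gaussian variables. This device is standard (see \cite{FKM}); we give the details because $u^\eps$ depends on $\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:rate}(iii)]
We may assume that $J$ is compact. Fix $\gamma\in(0,1)$, and let $v=\sigma^2\ell$ and $b=v^{1-\gamma}$. Choose $n\asymp1/b$ points $y_k$, spaced $3b$ apart, with $[y_k,y_k+v]\subset J$. Define
\[
\mathsf B_k=[t-b^2,t]\times[y_k-b,y_k+b],\qquad F_k=P_{(t,y_k+v)}-P_{(t,y_k)},\qquad\xi_k=\int_{\mathsf B_k}F_k\,dW .
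\]
Plancherel's theorem gives $\int_0^\infty\|p_\tau(\cdot+v)-p_\tau\|_{L^2}^2\,d\tau=v$. The part of this integral where $\tau>b^2$ or $|y|>b$ is at most $Cv^2/b=Cv^{1+\gamma}$. The boxes are disjoint, so the $\xi_k$ are i.i.d.\ centered Gaussians of variance $(1+o(1))v$. Therefore
\[
\min_k\xi_k=-(1+\oP(1))\sqrt{2v\log n}=-\big(2\sqrt{1-\gamma}+\oP(1)\big)\sigma\eta .
\]

By the mild equation, BDG, \eqref{eq:mom} for $u^\eps$, and Lemma~\ref{lem:cont},
\[
\big\|u^\eps(t,y_k+v)-u^\eps(t,y_k)-\sigma u^\eps(t-b^2,y_k)\,\xi_k\big\|_r\le C_r\big(v+v^{(1+\gamma)/2}+v^{1/2}b^{1/8}\big).
\]
The three terms come from the initial data, the noise outside $\mathsf B_k$, and the variation of $u^\eps$ within $\mathsf B_k$. Taking $r$ large, we see that the maximum of these errors over $k$ is $\oP(v^{1/2})=\oP(\eta)$.

Near $\{t\}\times J$, the fields $u^\eps$ are tight in the uniform topology by Lemma~\ref{lem:cont}. They are bounded below in probability there, by part (i) and \eqref{eq:pos}. Hence
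\[
\min_k\big(\log u^\eps(t,y_k+v)-\log u^\eps(t,y_k)\big)=-\big(2\sqrt{1-\gamma}+\oP(1)\big)\sigma^2\eta .
\]
This statement involves only the law of $u^\eps$.

If $\cG^\eps(t,\cdot)$ vanishes somewhere in $J$, there is nothing to prove. Otherwise \eqref{eq:mono} shows that every increment of $\log\cG^\eps(t,\cdot)$ over distance $v$ in $J$ is at least $-Av=-\sigma^2\eta$. So under any coupling,
\[
2\sup_J|\log\cG^\eps(t,\cdot)-\log u^\eps(t,\cdot)|\ge\big(2\sqrt{1-\gamma}-1+\oP(1)\big)\sigma^2\eta .
\]
Since $\gamma$ is arbitrary and $\sigma^2\eta\sim\frac\sigma4\eps^{1/4}\log(1/\eps)$, the result follows.
\end{proof}

\subsection{Stationary, flat and narrow wedge data}

\begin{proof}[Proof of Corollary~\ref{cor}]
For the narrow wedge, $\cG^\eps(0,y)=Ae^{-Ay}\one_{y\ge0}$, so Theorem~\ref{thm:conv}(i) applies. For flat data, $e^{-a}\le\cG^\eps(0,\cdot)\le1$, so Theorem~\ref{thm:rate} applies with $f^\eps=1$.

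For exponential gaps we use the Koml\'os--Major--Tusn\'ady theorem (\cite{KMT}; see also \cite[Section 7.5]{EK}). It states that a unit rate Poisson process $\Pi$ and a Brownian motion $B$ can be coupled so that
\[
\sup_{y\ge0}\frac{|\Pi(y)-y-B(y)|}{\log(2+y)}<\infty\qquad\text{almost surely}.
\]
Apply this on both half-lines and rescale, enlarging $\cF_0$ if necessary. We obtain two-sided Brownian motions $B^\eps$ with
\[
\sup_{y\in\RR}\frac{|\log\cG^\eps(0,y)-\sigma B^\eps(y)|}{\log(2+|y|)}=\OP(\eta).
\]
Take $f^\eps=e^{\sigma B^\eps}$. Since $B^\eps$ grows sublinearly, Assumption~\ref{as} and \eqref{eq:f} hold. The additional conditions of Theorem~\ref{thm:rate}(ii) follow from the last display and L\'evy's modulus of continuity. All parts of Theorem~\ref{thm:rate} therefore apply.
\end{proof}

\end{document}
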